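# The menu size needed to sell k goods ε-optimally is Θ(ε^(−k))

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers a menu of lotteries over k goods to one additive buyer. We show that for every fixed k ≥ 2, the worst-case number of menu entries needed to come within ε of the optimal revenue is Θ(ε^(−k)). This holds for additive loss with values in [0,1], whether the values are i.i.d., independent or correlated. It also holds for multiplicative loss with independent, possibly unbounded values. For two goods the best previous additive bounds were Ω(ε^(−1/4)) and O(ε^(−4)). The result settles a problem posed by Gonczarowski (STOC 2018).

## 1. Introduction

### The problem

A *mechanism* consists of Borel maps $q:\mathbb R_+^k\to[0,1]^k$ (allocation) and $s:\mathbb R_+^k\to\mathbb R_+$ (payment). With $\ell_x(y)=q(x)\cdot y-s(x)$, it must satisfy
$$u(x):=\ell_x(x)\ge\max\{0,\ell_{x'}(x)\}\qquad\text{for all }x,x'.$$
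Requiring nonnegative payments loses no revenue [HN19]. The *menu size* is the number of distinct nonzero entries $(q(x),s(x))$. The null entry is always available.

For a distribution $F$, let $\mathrm{Rev}(F)$ be the supremum of $\mathbb E_{X\sim F}\,s(X)$ over all mechanisms. Let $\mathrm{Rev}_N(F)$ be the supremum over mechanisms of menu size at most $N$. Define:

- $A_k(\varepsilon)$: the least $N$ with $\mathrm{Rev}_N(F)\ge \mathrm{Rev}(F)-\varepsilon$ for every distribution $F$ on $[0,1]^k$.
- $M_k(\varepsilon)$: the least $N$ with $\mathrm{Rev}_N(F)\ge(1-\varepsilon)\mathrm{Rev}(F)$ for every product distribution $F$ on $\mathbb R_+^k$.

For one good, a single entry suffices [M81].

### Previous results

- Hart and Nisan [HN19] proved $A_2(\varepsilon)=O(\varepsilon^{-4})$. For fixed $k$, rounding arguments give $\varepsilon^{-O(k)}$ [HN19, DHN14].
- Babaioff, Gonczarowski and Nisan [BGN17] proved $M_k(\varepsilon)\le(\log k/\varepsilon)^{O(k)}$. In the different regime $\varepsilon=1/k$ they proved a lower bound $2^{\Omega(k)}$.
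- Gonczarowski [G18] proved the lower bound $\Omega(\varepsilon^{-1/4})$, using two i.i.d. goods. He also proved an upper bound $O(\varepsilon^{-2})$ for two goods under the McAfee–McMillan hazard condition. He wrote that a tight bound "remains open, for correlated as well as product (even i.i.d.) distributions."
- Lahr, Niemeyer and Pycia [LNP26] recently showed that exactly optimal menus are generically infinite.

To our knowledge, the exponent was not known for any $k\ge2$, and no lower bound with an exponent growing with $k$ was known.

### The result

**Theorem.** Fix $k\ge2$ and let $0<\varepsilon<1$.

1. $A_k(\varepsilon)\le\lceil 3k/\varepsilon\rceil^k$.
2. There is $c_k>0$ such that for all sufficiently small $\varepsilon$, some finitely supported distribution $F$ on $[1/2,1]$ satisfies
$$\mathrm{Rev}_N(F^k)<\mathrm{Rev}(F^k)-\varepsilon\qquad\text{for all }N\le c_k\varepsilon^{-k}.$$
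3. $M_k(\varepsilon)=O_k(\varepsilon^{-k})$.

In part 2 we have $\mathrm{Rev}(F^k)\le k$, so the lower bound also applies to multiplicative loss. Hence
$$A_k(\varepsilon)=\Theta_k(\varepsilon^{-k})\qquad\text{and}\qquad M_k(\varepsilon)=\Theta_k(\varepsilon^{-k}),$$
and both statements remain true when restricted to i.i.d. values.

The deterministic communication complexity of a mechanism is the logarithm of its menu size [BGN17]. The theorem therefore sharpens the bound $\Theta(\log(1/\varepsilon))$ of [G18] to $k\log_2(1/\varepsilon)+O_k(1)$ bits.

The theorem concerns the worst case for fixed $k$. Our hard distribution depends on $\varepsilon$, whereas that of [G18] does not. We do not address fixed $\varepsilon$ with $k\to\infty$.

### The method

The starting idea comes from van Eck, Kleer and van Leeuwaarden [EKL26], who build on Wang [W23] to solve robust finite-menu pricing of one good. In their analysis, Nature answers a menu with a discrete *equal-revenue ladder*, which leaves the seller indifferent among the prices. The cost of using finitely many prices then splits into one term per rung, and is of first order in the spacing of the rungs.

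Here Nature must move first, so one ladder has to defeat every small menu. We give each good roughly the $k$-th root of an equal-revenue ladder with $n$ steps. The product distribution makes the seller almost indifferent among a large family of mechanisms. The remaining differences in revenue again split into one term per rung, at total scale $1/n$.

We then space the rungs slightly unevenly. A near-optimal utility function must put most of its kinks near a family of corrugated hypersurfaces. A Monge–Ampère estimate shows that this takes $\Omega(n^k)$ affine pieces.

Throughout, $c,C>0$ are constants that depend **only on $k$** and may change from line to line. The vectors $e_i$ are the unit vectors, and $\mathbf 1=(1,\dots,1)$.

## 2. The upper bound for bounded values

The first lemma is a version of the classical polytope approximation of Dudley [D74] and Bronshtein–Ivanov [BI75].

**Lemma 1.** Given a mechanism, a box $\prod_i[0,R_i]$ and $\delta>0$, there are at most $\prod_i\lceil2\sqrt{R_i}/\delta\rceil$ types $x'$ in the box such that $\max_{x'}\ell_{x'}\ge u-k\delta^2/4$ on the box.

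*Proof.* Let $\omega_i(x)=x_i/\sqrt{R_i}+\sqrt{R_i}\,q_i(x)\in[0,2\sqrt{R_i}]$. Cover the range of $\omega$ by cubes of side $\delta$. Choose one type for each cube that the image meets. If $\omega(x)$ and $\omega(x')$ lie in the same cube, then
$$u(x)-\ell_{x'}(x)\le(q(x)-q(x'))\cdot(x-x')\le\tfrac14|\omega(x)-\omega(x')|^2\le k\delta^2/4 .$$
The first inequality is $\ell_x(x')\le u(x')$. The second is $ab\le(a+b)^2/4$ in each coordinate. ∎

The second lemma is the standard discounting argument; see [HN19, DHN14]. For a finite menu, let $u'$ be its utility function. Let $\pi(x)$ be the lowest price among the entries that are optimal for $x$. If all prices are divided by $1+\gamma$, then type $x$ chooses as type $(1+\gamma)x$ did before. It therefore pays at least $\pi((1+\gamma)x)/(1+\gamma)$.

**Lemma 2.** Let $\ell(y)=q\cdot y-p$, $\gamma>0$ and $x^+=(1+\gamma)x$. If $u'(x)\le\ell(x)+\Delta_1$ and $u'(x^+)\ge\ell(x^+)-\Delta_2$, then
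$$\pi(x^+)\ge p-\frac{(1+\gamma)\Delta_1+\Delta_2}{\gamma}.$$

*Proof.* We have the identity
$$\gamma p=\ell(x^+)-(1+\gamma)\ell(x).\tag{1}$$
The same identity for the cheapest optimal entry at $x^+$ gives $\gamma\pi(x^+)\ge u'(x^+)-(1+\gamma)u'(x)$. Now use the two hypotheses. ∎

**Proof of part 1.** Take any mechanism and put $\gamma=\varepsilon/(2k)$. Apply Lemma 1 with $R_i=1+\gamma$ and $\delta=2\gamma$. This gives a menu with at most $\lceil3k/\varepsilon\rceil^k$ entries.

For $x\in[0,1]^k$, Lemma 2 applies with $\ell=\ell_x$, $\Delta_1=0$ and $\Delta_2=k\gamma^2$. After discounting, type $x$ pays at least
$$\frac{s(x)-k\gamma}{1+\gamma}\ge s(x)-2k\gamma=s(x)-\varepsilon,$$
because $s(x)\le k$. ∎

## 3. The hard distribution

We use three parameters, chosen in this order: a small $\lambda\in(0,1]$, a large integer $K\ge8$, and a large multiple $n$ of $K$. In the end, $\lambda$ and $K$ depend only on $k$.

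### 3.1 The ladder

Let $w(\sigma)=\{\sigma\}(1-\{\sigma\})$, where $\{\sigma\}$ is the fractional part. The function $w$ is 1-Lipschitz, takes values in $[0,1/4]$, and has $w''=-2$ off the integers. For $j\in\mathbb Z$ put
$$z_j=j+w(j/K),\qquad g_j=z_{j+1}-z_j\in[1-1/K,\;1+1/K].$$
Then $z_0=0$ and $z_n=n$.

The distribution $F$ is supported on the points $y_j=(n+z_j)/(2n)$ for $0\le j\le n$. Its tail probabilities $T_j=F([y_j,1])$ are defined by
$$T_0=1,\qquad T_{j+1}=\frac{T_j}{1+\alpha\,(y_{j+1}-y_j)/y_j},\qquad \alpha=\frac{1+\lambda/n}{k}.$$

The choice $\alpha=1$ would give the equal-revenue ladder $T_j=y_0/y_j$. Since $1/k\le\alpha\le1$, we have $T_n\ge1/2$. For $j<n$, the mass $f_j=T_j-T_{j+1}$ satisfies
$$2n\,f_jy_j=\alpha T_{j+1}g_j,\qquad f_j\ge c/n.\tag{2}$$

### 3.2 An exact revenue formula

For $t\in\mathbb Z^k$ write $z(t)=(z_{t_1},\dots,z_{t_k})$. For $t\in\{0,\dots,n\}^k$ define $y(t)$ in the same way. Given a mechanism, write $q(t)$ for the allocation of type $y(t)$, and put
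$$V(t)=2n\,u(y(t)),\qquad D(t,t')=V(t')-V(t)-q(t)\cdot(z(t')-z(t)).$$
Incentive compatibility on the support says exactly that $D\ge0$. Let $D_i(t)=D(t,t+e_i)$. Let $J$ be the random index with $y(J)\sim F^k$.

**Lemma 3.** Every mechanism satisfies
$$\begin{aligned}
2n\,(\mathbb E s-kT_n)={}&\frac\lambda n\,\mathbb E V(J)-2n\sum_i\mathbb E\big[(1-q_i(J))\,1_{\{J_i=n\}}\big]\\
&-\alpha\sum_i\mathbb E V(0,J_{-i})-\alpha\sum_i\mathbb E\sum_{j<n}T_{j+1}D_i(j,J_{-i}).
\end{aligned}\tag{3}$$
All three subtracted terms are nonnegative.

*Proof.* This is a discrete form of the usual integration by parts in multidimensional screening. Fix $i$ and $J_{-i}$, and display only coordinate $i$. By (2),
$$\begin{aligned}
2n\sum_{j<n}f_jy_jq_i(j)&=\alpha\sum_{j<n}T_{j+1}\big(V(j+1)-V(j)-D_i(j)\big)\\
&=\alpha\Big(\mathbb E[V\mid J_{-i}]-V(0)-\sum_{j<n}T_{j+1}D_i(j)\Big).
\end{aligned}$$
The top value $y_n=1$ contributes $2nT_nq_i(n)$. Average over $J_{-i}$, sum over $i$, and subtract $\mathbb EV$. Finally use $k\alpha-1=\lambda/n$. ∎

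### 3.3 A good large menu

Put $a=2^{-k-4}$.

**Lemma 4.** $2n\,(\mathrm{Rev}(F^k)-kT_n)\ge4a\lambda-C/\sqrt K$.

*Proof.* Let $b=4/K$. For $t\in\{0,\dots,n\}^k$ put
$$S(t)=\sum_iz_{t_i}-(k-1)n,\qquad U(t)=\tfrac12\big(S(t)_+\big)^2+\tfrac b2\big(|z(t)|^2-kn^2\big).$$
Call $t$ *active* if $U(t)>0$. This implies $S(t)>0$. Set $V=U_+/(2n)$. Set $q(t)=0$ if $t$ is inactive, and otherwise
$$q(t)=\frac{Q(t)}{2n},\qquad Q(t)=\big(S(t)+\tfrac12\big)\mathbf 1+b\,z(t).$$
Since $S\le n$ and $b\le1/2$, we have $q(t)\in[0,1]^k$.

*Incentive constraints.* If $t$ is inactive, then $D(t,t')=V(t')\ge0$.

Let $t$ be active, and put $h=S(t')-S(t)$ and $\zeta=z(t')-z(t)$. If $S(t')\ge0$, then
$$U(t')-U(t)-Q(t)\cdot\zeta=\tfrac12h(h-1)+\tfrac b2|\zeta|^2.\tag{4}$$
This is nonnegative, because
$$h(h-1)\ge-\operatorname{dist}(h,\mathbb Z)\ge-\|t'-t\|_1/K\qquad\text{and}\qquad|\zeta|^2\ge\|t'-t\|_1/4 .$$
If $S(t')<0$, the left side of (4) is at least $-\frac12S(t)^2+(S(t)+\frac12)S(t)>0$. In both cases $D(t,t')\ge0$.

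*The terms $D_i$.* The function $U$ is nondecreasing. If $t$ is active, so is $t+e_i$, and (4) gives $D_i(t)\le C/(Kn)$. If $t$ and $t+e_i$ are both inactive, then $D_i(t)=0$.

On each line in direction $e_i$, at most one $t$ is inactive with $t+e_i$ active. At that point $S(t)_+\le n\sqrt{bk}$, so
$$2nD_i(t)=U(t+e_i)\le U(t+e_i)-U(t)\le2\big(S(t)_++2\big)+2bn\le Cn/\sqrt K.$$
Thus the sum of $D_i$ along each such line is at most $C/\sqrt K$.

*The boundary.* Now reset $q_i(t)=1$ whenever $t_i=n$, keeping $V$ unchanged. This can only increase $D(t,t')$. It does not change $D_j(t)$ for $j\ne i$.

If some $t_i=0$, then $S(t)\le0$ and so $V(t)=0$. The prices $q(t)\cdot y(t)-V(t)/(2n)$ are nonnegative, because $D(t,0)\ge0$ and $V(0)=0$. Offering these entries therefore defines a mechanism.

For this mechanism, the first two subtracted terms in (3) vanish and the third is at most $C/\sqrt K$. Finally,
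$$\mathbb EV\ge T_n^k\,V(n\mathbf 1)\ge2^{-k}n/4=4an.\qquad∎$$

## 4. Every near-optimal menu is large

Take $K$ so large, given $\lambda$, that the bound in Lemma 4 is at least $3a\lambda$. In this section, fix a mechanism of finite menu size $N$ with
$$\mathbb Es\ge\mathrm{Rev}(F^k)-a\lambda/n.\tag{5}$$

Extend $u$ to $\mathbb R^k$ as the maximum over the menu, and put
$$v(x)=2n\,u\Big(\frac{n\mathbf 1+x}{2n}\Big).$$
The function $v$ is nonnegative, nondecreasing and convex. It is a maximum of affine functions whose slopes form a set $\mathcal Q\subset[0,1]^k$ with $|\mathcal Q|\le N+1$. Also $V(t)=v(z(t))$ and $q(t)\in\partial v(z(t))$.

By (5), the left side of (3) is at least $a\lambda$. So $\mathbb EV\ge an$. Since $V\le2kn$, each subtracted term in (3) is at most $2k\lambda$. Put $\Lambda=\{0,\dots,n-1\}^k$. Using $T_n\ge1/2$ and $f_j\ge c/n$, we obtain
$$v(n\mathbf 1)\ge an,\qquad v(n\mathbf 1-ne_i)\le C\lambda,\qquad\sum_{t\in\Lambda}D_i(t)\le C\lambda n^{k-1}\quad\text{for all }i.\tag{6}$$

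### 4.1 Notation and plan

Let $\xi:\mathbb R\to\mathbb R$ be the piecewise linear function with $\xi(z_j)=j$. It is 2-Lipschitz. On $[z_j,z_{j+1}]$, the number $\sigma-\xi(\sigma)$ is a convex combination of $w(j/K)$ and $w((j+1)/K)$. Hence
$$|\xi(\sigma)-\sigma|\le\tfrac14,\qquad|\xi(\sigma)-\sigma+w(\sigma/K)|\le2/K.\tag{7}$$

Put $\Xi(x)=\sum_i\xi(x_i)$. The hypersurfaces $\{\Xi=m\}$ with $m\in\mathbb Z$ are the *sheets*. Let
$$G(\rho)=\{x:\operatorname{dist}(\Xi(x),\mathbb Z)\ge\rho\}.$$

Fix the constants
$$L=\frac1{6(k+1)},\qquad\theta=\frac{L^2}{16},\qquad\beta=\frac a{14k},$$
which depend only on $k$. Assume $K\ge8k/L^2$ and $\beta n\ge10K$. Let $\Omega_j=[j\beta n,(1-j\beta)n]^k$ and $\eta=\lambda+1/K$.

We measure curvature by
$$\kappa_v(x)=v(x+\theta e_1)+v(x-\theta e_1)-2v(x)\ge0.$$

We will prove three facts:

- The total curvature is large (Lemma 6).
- Little of it lies away from the sheets (Lemma 8).
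- For a small menu, a fixed fraction of it lies away from the sheets, up to a small error (Lemma 10).

We begin with a general bound. For a set $B$, write $\partial v(B)=\bigcup_{x\in B}\partial v(x)$.

**Lemma 5.** Let $0<h\le n$, and let $R$ be an integer with $1\le R\le k+4$. Then
$$\sum_{o\in h\mathbb Z^k\cap[0,n]^k}\operatorname{diam}\partial v\big(o+[-Rh,Rh]^k\big)\le C(n/h)^{k-1}.$$

*Proof.* Put $H=2kRh$ and $\Delta_i(o)=v(o+He_i)+v(o-He_i)-2v(o)$. Take $p\in\partial v(o)$. The function $\psi(x)=v(x)-v(o)-p\cdot(x-o)$ is convex and nonnegative. It is at most $\sum_i\Delta_i(o)$ at the points $o\pm He_j$, and hence on the $\ell_1$-ball of radius $H$ about $o$.

If $x\in o+[-Rh,Rh]^k$, the points $x\pm\frac H2e_j$ lie in this ball. For $p'\in\partial v(x)$ we have $\psi(x\pm\frac H2e_j)\ge\pm\frac H2(p_j'-p_j)$. So the diameter in question is at most $C\sum_i\Delta_i(o)/H$.

The quantity $\Delta_i(o)/H$ is the difference of two consecutive difference quotients of $v$, each in $[0,1]$. Along a line in direction $e_i$, its sum splits into $2kR$ telescoping sums, each at most 1. There are at most $C(n/h)^{k-1}$ such lines. ∎

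### 4.2 The total curvature is large

**Lemma 6.** For $n$ large, $\int_{\Omega_4}\kappa_v\ge c\,n^{k-1}$.

*Proof.* The polytope $\{x\in[0,n]^k:\sum_ix_i\le(k-1)n\}$ is the convex hull of the vertices of the cube other than $n\mathbf 1$. By (6), monotonicity and convexity, $0\le v\le C\lambda$ on this polytope.

Fix $x_2,\dots,x_k\in[(1-7\beta)n,(1-6\beta)n]$ and let $\varphi(\sigma)=v(\sigma,x_2,\dots,x_k)$. Then $0\le\varphi\le C\lambda$ on $[0,6\beta n]$. So the right derivative satisfies $\varphi'(5\beta n)\le C/n$.

Since the slopes of $v$ lie in $[0,1]^k$,
$$\varphi((1-5\beta)n)\ge an-7k\beta n=an/2.$$
Hence $\varphi'((1-5\beta)n)\ge a/2-C/n$. For large $n$, the measure $\varphi''$ therefore has mass at least $a/4$ on $[5\beta n,(1-5\beta)n]$.

Along this line, $\kappa_v$ is the convolution of $\varphi''$ with the kernel $(\theta-|\sigma|)_+$, which has integral $\theta^2$. So the integral of $\kappa_v$ over the part of the line in $\Omega_4$ is at least $\theta^2a/4$. Integrate over $x_2,\dots,x_k$. ∎

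### 4.3 Near-optimality pushes the curvature onto the sheets

First we show that all goods are allocated with nearly the same probability.

**Lemma 7.** For all $i,j$, we have $\sum_{t\in\Lambda}|q_i(t)-q_j(t)|\le C\eta n^k$.

*Proof.* Let $i\ne j$ and $t\in\Lambda$. Expanding $D(t+e_j,t+e_i)\ge0$ gives
$$g_{t_i}\big[q_i(t+e_j)-q_i(t)\big]\le g_{t_j}\big[q_j(t+e_j)-q_j(t)\big]+D_i(t)-D_j(t).$$
The bracket on the right is nonnegative by convexity. Therefore
$$q_i(t+e_j)-q_i(t)\le(1+4/K)\big[q_j(t+e_j)-q_j(t)\big]+2D_i(t).$$
Let $t^0$ be $t$ with its $j$-th coordinate replaced by 0. Summing from $t^0$ to $t$ gives
$$\big(q_i(t)-q_j(t)\big)_+\le q_i(t^0)+\frac4K+2\sum_{m=0}^{n-1}D_i(t^0+me_j).$$

We also have $q_i(t^0)\le2(V(t^0+e_i)-V(t^0))$. By (6), $0\le V\le C\lambda$ on the face $t_j=0$. So the sum of $q_i(t^0)$ along any line in direction $e_i$ in this face is at most $C\lambda$.

Sum the last display over $t\in\Lambda$ and use (6) for its final term. Then exchange $i$ and $j$. ∎

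**Lemma 8.** $\int_{\Omega_3\cap G(2\theta)}\kappa_v\le C\eta\,n^{k-1}$.

*Proof.* Let $\mathcal R$ be the set of $r\in\mathbb Z^k$ with $\|r\|_\infty\le k$ and $\sum_ir_i\in\{0,1\}$. Put $D^*(t)=\max_{r\in\mathcal R}D(t,t+r)$.

*Step 1.* We show that
$$\sum_{t\in\Omega_2\cap\mathbb Z^k}D^*(t)\le C\eta n^{k-1}.\tag{8}$$

Write $r\in\mathcal R$ as $r=e+\tau$, where $e\in\{0,e_1\}$ and $\sum_i\tau_i=0$. The inequality $D(t+r,t+e)\ge0$ gives
$$\begin{aligned}
D(t,t+r)&\le D(t,t+e)+\big(q(t+r)-q(t)\big)\cdot\big(z(t+r)-z(t+e)\big)\\
&\le D(t,t+e)+\tau\cdot\big(q(t+r)-q(t)\big)+\frac CK\,|q(t+r)-q(t)|.
\end{aligned}$$

Let $\chi:\mathbb R^k\to[0,1]$ be a $C/n$-Lipschitz function that equals 1 on $\Omega_2$ and 0 outside $\Omega_1$. Multiply by $\chi(t)$ and sum over $t$. The three terms contribute as follows.

- The first contributes at most $C\lambda n^{k-1}$, by (6).
- The second contributes $\sum_{t\in\Lambda}(\chi(t-r)-\chi(t))\,\tau\cdot q(t)$. Since $\sum_i\tau_i=0$, Lemma 7 bounds this by $C\eta n^{k-1}$.
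- The third contributes at most $Cn^{k-1}/K$, by Lemma 5 with $h=1$ and $R=k+1$.

Summing over the boundedly many $r\in\mathcal R$ proves (8).

*Step 2.* Let $x\in\Omega_3\cap G(2\theta)$ and $m=\lfloor\Xi(x)\rfloor$. Define $t=t(x)\in\mathbb Z^k$ by $t_i=\lfloor\xi(x_i)\rfloor$ for $i\ge2$ and $\sum_it_i=m$. Then $-(k-1)<\xi(x_1)-t_1<1$. In particular $t\in\Omega_2$.

Let $x'$ be any of the three points $x$ and $x\pm\theta e_1$. The point $(\xi(x'_i))_i$ has coordinate sum in $[m,m+1]$. It lies in a unit lattice cube contained in $t+[-k,k]^k$.

The part of that cube with coordinate sum in $[m,m+1]$ is a polytope with integer vertices, because an edge of the cube meets an integer level only at its endpoints. These vertices have the form $t+r$ with $r\in\mathcal R$. The coordinatewise inverse of $\xi$ is affine on the cube. So $x'$ is a convex combination of points $z(t+r)$ with $r\in\mathcal R$.

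By convexity,
$$0\le v(x')-V(t)-q(t)\cdot(x'-z(t))\le D^*(t).$$
Hence $\kappa_v(x)\le2D^*(t(x))$. Each $t$ equals $t(x)$ on a set of volume at most $C$. Integrate and apply (8). ∎

### 4.4 Small menus cannot follow the sheets

The next lemma uses the uneven spacing of the ladder. Its constant does not depend on $K$.

**Lemma 9.** Let $P\subset\mathbb R^k$ be a compact convex set of dimension $k-1$ that contains a segment of length $K$. Then
$$\operatorname{vol}_{k-1}\big(P\cap G(4\theta)\big)\ge c\operatorname{vol}_{k-1}(P).$$

*Proof.* Consider first any segment of length $K/2$. It crosses the hyperplanes $x_i\in K\mathbb Z$ at no more than $k$ points. So it has a piece of length $3LK$ inside one closed cube of the grid $K\mathbb Z^k$.

On that cube, $\sum_i(x_i-w(x_i/K))$ is a quadratic with Hessian $2K^{-2}I$. By (7), it differs from $\Xi$ by at most $2k/K$. Take three points of the piece with consecutive distances $LK$. The second difference of $\Xi$ at these points is within $8k/K\le L^2$ of $2L^2$. Its distance from $\mathbb Z$ is thus at least $L^2=16\theta$.

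So one of the three points lies in $G(4\theta)$. It follows that $G(4\theta)$ contains at least a third of the piece, which is a fraction $2L$ of the segment.

Now let $Y$ be uniform on $P$. Independently, let $Y'$ be uniform on a segment of length $K$ in $P$. Given $Y$, the midpoint $(Y+Y')/2$ is uniform on a segment of length $K/2$. So it lies in $G(4\theta)$ with probability at least $2L$.

Given $Y'$, the midpoint is uniform on a half-size copy of $P$ inside $P$. So its density is at most $2^{k-1}/\operatorname{vol}_{k-1}(P)$. The lemma follows with $c=2^{2-k}L$. ∎

**Lemma 10.**
$$\int_{\Omega_4}\kappa_v\le C\int_{\Omega_3\cap G(2\theta)}\kappa_v+CK^{k+1}\Big(\frac{N+1}{n^k}\Big)^{(k-1)/k^2}n^{k-1}.$$

*Proof.* For $o\in K\mathbb Z^k$, write $B_o(j)=o+[-jK,jK]^k$ and $B_o=B_o(4)$. We use only those $o$ for which $B_o(1/2)$ meets $\Omega_4$. These cubes $B_o(1/2)$ cover $\Omega_4$. The cubes $B_o$ lie in $\Omega_3$, and each point belongs to at most $9^k$ of them.

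*Step 1: replace $v$ locally by a function whose faces are all long.*

Fix $o$. Subdivide the boundary of $B_o$ into polytopes on which $v$ is affine, and let $\mathcal V$ be the set of their vertices. Let $\tilde v:B_o\to\mathbb R$ be the lower convex envelope of the points $(x,v(x))$ with $x\in\mathcal V$. Then $\tilde v\ge v$, with equality on the boundary of $B_o$. Put
$$d_o=\max_{B_o}(\tilde v-v).$$

The function $\tilde v$ is affine on the cells of a polyhedral subdivision of $B_o$ whose vertices all lie on the boundary of $B_o$. In the interior, the distributional derivative $\mu=\partial_1^2\tilde v$ is a nonnegative combination of the surface measures of the $(k-1)$-dimensional faces of this subdivision.

A face that meets $B_o(1)$ also reaches the boundary of $B_o$. So its intersection with $B_o(2)$ contains a segment of length $K$. Applying Lemma 9 to each such intersection gives
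$$\mu(B_o(1))\le C\mu\big(B_o(2)\cap G(4\theta)\big).$$

For Borel sets $A\subset B_o(3)$,
$$\int_A\kappa_{\tilde v}=\int_{-\theta}^{\theta}(\theta-|\sigma|)\,\mu(A+\sigma e_1)\,d\sigma.$$
Moving a point of $G(4\theta)$ by at most $\theta$ in direction $e_1$ keeps it in $G(2\theta)$. Therefore
$$\int_{B_o(1/2)}\kappa_{\tilde v}\le\theta^2\mu(B_o(1))\le C\theta^2\mu\big(B_o(2)\cap G(4\theta)\big)\le C\int_{B_o(3)\cap G(2\theta)}\kappa_{\tilde v}.$$

On $B_o(3)$ we have $|\kappa_v-\kappa_{\tilde v}|\le2d_o$. Summing over $o$ gives
$$\int_{\Omega_4}\kappa_v\le C\int_{\Omega_3\cap G(2\theta)}\kappa_v+CK^k\sum_od_o.\tag{9}$$

*Step 2: bound $\sum_o d_o$ by the menu size.*

We use the argument behind Aleksandrov's maximum principle. Consider only those $o$ with $d_o>0$. Let the maximum $d_o$ be attained at $x_0$, which is interior to $B_o$, and take $p_0\in\partial\tilde v(x_0)$. Let $W_o$ be the open ball about $p_0$ of radius $r_o=d_o/\operatorname{diam}B_o$.

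For $p\in W_o$, the convex function
$$x\mapsto v(x)-\tilde v(x_0)-p\cdot(x-x_0)$$
equals $-d_o$ at $x_0$ and exceeds $-d_o$ on the boundary of $B_o$. So it has a global minimizer, and all its global minimizers lie in $B_o$. This has two consequences:

- $W_o\subset\partial v(B_o)\subset[0,1]^k$.
- Each $p$ lies in at most $9^k$ of the balls $W_o$, since the minimizers of $v(x)-p\cdot x$ do not depend on $o$.

Let $\rho_o=\operatorname{diam}\partial v(B_o)$. The set $\partial v(B_o)$ contains a point of $\mathcal Q$, so $\operatorname{dist}(p,\mathcal Q)\le\rho_o$ on $W_o$. Hence
$$\sum_or_o^k\rho_o^{1-k}\le C\int_{[0,1]^k}\operatorname{dist}(p,\mathcal Q)^{1-k}\,dp\le C|\mathcal Q|^{1-1/k}.$$
For the last bound, the ball of radius $|\mathcal Q|^{-1/k}$ about each point of $\mathcal Q$ accounts for at most $C|\mathcal Q|^{-1/k}$. Outside these balls, the integrand is at most $|\mathcal Q|^{1-1/k}$.

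Lemma 5 with $h=K$ and $R=4$ gives $\sum_o\rho_o\le Cn^{k-1}$. By Hölder's inequality,
$$\sum_or_o\le\Big(\sum_or_o^k\rho_o^{1-k}\Big)^{1/k}\Big(\sum_o\rho_o\Big)^{(k-1)/k}\le C\Big(\frac{N+1}{n^k}\Big)^{(k-1)/k^2}n^{k-1}.$$
Since $d_o\le CKr_o$, the lemma follows from (9). ∎

### 4.5 Proof of part 2

Lemmas 6, 8 and 10 together give
$$c\le C\Big(\lambda+\frac1K\Big)+CK^{k+1}\Big(\frac{N+1}{n^k}\Big)^{(k-1)/k^2},$$
where $c$ and $C$ depend only on $k$.

Choose $\lambda$ with $C\lambda\le c/4$. Then choose $K$ so that $C/K\le c/4$ and the earlier requirements on $K$ hold. Both choices depend only on $k$. For every sufficiently large multiple $n$ of $K$, any mechanism satisfying (5) then has $N+1\ge c'n^k$, where $c'>0$ depends only on $k$.

Given a small $\varepsilon$, let $n$ be the largest multiple of $K$ with $a\lambda/n>\varepsilon$. Then $n=\Theta_k(1/\varepsilon)$. Whenever $N+1<c'n^k$,
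$$\mathrm{Rev}_N(F^k)\le\mathrm{Rev}(F^k)-a\lambda/n<\mathrm{Rev}(F^k)-\varepsilon.\qquad∎$$

## 5. Unbounded independent values

We now prove part 3. As in [BGN17], we discard types with two high values and treat a single high value as a one-good problem. The sharp count comes from applying Lemma 1 at a precision that depends on the scale.

We use two published facts:

- For one good, $\mathrm{Rev}(X)=\sup_pp\Pr(X>p)$ [M81].
- For independent groups of goods, $\mathrm{Rev}(F\times F')\le2(\mathrm{Rev}(F)+\mathrm{Rev}(F'))$ [HN17]. Hence $\mathrm{Rev}(X)\le C\sum_i\mathrm{Rev}(X_i)$ when the $X_i$ are independent.

If $\max_i\mathrm{Rev}(X_i)$ is $0$ or $\infty$, then $\mathrm{Rev}_1=\mathrm{Rev}$. Otherwise rescale so that this maximum is 1. Then $\Pr(X_i>y)\le1/y$ and $1\le\mathrm{Rev}(X)\le C$.

Fix a mechanism and $\varepsilon\le1/3$. It suffices to find a menu with at most $C\varepsilon^{-k}$ entries and revenue at least $\mathbb Es(X)-C\varepsilon$. Put
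$$H_1=\varepsilon^{-1},\quad H_2=\varepsilon^{-3},\quad H_3=\varepsilon^{-8},\qquad x'=(1+\varepsilon)x,\quad x''=(1+\varepsilon)^2x\le2x.$$
The functions $q^i(y)=q_i(ye_i)$ and $s^i(y)=s(ye_i)$ form a one-good mechanism. Let $b_i=q^i(H_3)$.

### 5.1 The menu

**Core entries.** Consider each $m\in\mathbb Z_{\ge0}^k$ with $2^{m_i}\le4H_2$ for all $i$, and write $|m|=\sum_im_i$. Take the entries given by Lemma 1 for the box $\prod_i[0,2^{m_i}]$ with $\delta=\varepsilon2^{|m|/3}$. In each entry, replace every $q_i$ by $\min(q_i,b_i)$.

Such an entry has price $p\le4kH_2$. Before capping, it satisfies $q_iH_3-p\le u(H_3e_i)\le b_iH_3$. So capping lowers $q_i$ by at most $4kH_2/H_3$. It therefore lowers utilities on $[0,2H_2]^k$ by at most $C\varepsilon^2$.

**Axis entries.** For each $i$, include $(q^i(y)e_i,\,s^i(y))$ for every $y=H_3(1+\varepsilon)^{-j}\ge H_2$ with $j\in\mathbb Z_{\ge0}$.

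**Top entries.** For each $i$, choose $p_i\ge H_3$ such that $p_i\Pr(X_i'>p_i)$ is within $\varepsilon$ of $\sup_{p\ge H_3}p\Pr(X_i'>p)$. Include $\big(e_i,\;s^i(H_3)+(1-b_i)p_i\big)$.

**Size.** There are at most $C\varepsilon^{-1}\log(1/\varepsilon)$ axis and top entries. The number of core entries is at most
$$\sum_m\prod_i\big(1+2\varepsilon^{-1}2^{m_i/2-|m|/3}\big).$$
Expand the product and group the terms by their number $j$ of nonconstant factors.

- The terms with $j=0$ sum to at most $C\log^k(1/\varepsilon)$.
- The terms with $j=1$ sum to at most $C\varepsilon^{-1}H_2^{1/6}=C\varepsilon^{-3/2}$.
- The terms with $j\ge2$ sum to at most $C\varepsilon^{-k}\sum_m2^{-|m|/6}\le C\varepsilon^{-k}$.

Since $k\ge2$, the menu has at most $C\varepsilon^{-k}$ entries.

### 5.2 Its revenue

Define $u'$ and $\pi$ for this menu as in Section 2. On $[0,H_3]^k$, each top entry is no better than the corresponding axis entry at $H_3$. So $u'\le u$ there. We show that
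$$\mathbb E\,\pi(X'')\ge\mathbb Es(X)-C\varepsilon.\tag{10}$$
Dividing all prices by $(1+\varepsilon)^2$ then completes the proof. We split the types into three classes.

**Types in $[0,H_2]^k$.** Let $m$ be the least index whose box contains $x''$. By independence, each $m$ occurs with probability at most $4^k2^{-|m|}$.

Apply Lemma 2 with $\ell=\ell_x$, $1+\gamma=(1+\varepsilon)^2$, $\Delta_1=0$ and $\Delta_2=C\varepsilon^22^{2|m|/3}$. It gives $\pi(x'')\ge s(x)-C\varepsilon2^{2|m|/3}$. The expected loss on this class is at most $C\varepsilon\sum_m2^{-|m|/3}\le C\varepsilon$.

**Types in $\mathcal T_i=\{x:\ x_i>H_2,\ x_j\le H_1\text{ for all }j\ne i\}$.** This set has probability at most $\varepsilon^3$.

The entry $(q^i(x_i')e_i,s^i(x_i'))$ gives utility at most $\ell_x(x)$ at $x$. At $x'$ it gives $u(x_i'e_i)\ge\ell_x(x')-2kH_1$. By (1),
$$s^i(x_i')\ge s(x)-C\varepsilon^{-2}.\tag{11}$$

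Modify the one-good mechanism $(q^i,s^i)$ as follows. Values in $(H_3,p_i]$ receive the axis entry at $H_3$, and values above $p_i$ receive the $i$-th top entry. Call the resulting payment rule $\tilde s^i$.

The pair $(q^i-b_i,\;s^i-s^i(H_3))$ on $(H_3,\infty)$, extended by zero below, is a one-good mechanism with allocation at most $1-b_i$. Apply Myerson's theorem conditionally on $X_i'>H_3$. It shows that this mechanism earns at most $(1-b_i)\sup_{p\ge H_3}p\Pr(X_i'>p)$ from $X_i'$. By the choice of $p_i$ and by independence,
$$\mathbb E\big[\tilde s^i(X_i')\,1_{\mathcal T_i}(X)\big]\ge\mathbb E\big[s^i(X_i')\,1_{\mathcal T_i}(X)\big]-\varepsilon.\tag{12}$$

For $x\in\mathcal T_i$, let $\ell$ be the utility function of the entry that the modified mechanism assigns to $x_i'$. We check the two hypotheses of Lemma 2 at the point $x'$.

First, $u'(x_i'e_i)\le\ell(x')$. For $x_i'\le H_3$, this follows from $u'\le u$. For $x_i'>H_3$, note that every entry except the $i$-th top entry allocates at most $b_i$ of good $i$. Along the axis beyond $H_3$, such an entry is no better than the axis entry at $H_3$. The entry $\ell$ is the better of that axis entry and the top entry. In both cases, $u'(x')\le\ell(x')+2kH_1$.

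Second, $u'(x'')\ge\ell(x'')$. For $x_i'>H_3$, the entry $\ell$ is in the menu. Otherwise, the menu contains the axis entry of some $y\in[x_i',x_i'']$. That entry is at least as good as $\ell$ at $ye_i$ and has at least its slope. So it is at least as good as $\ell$ at $x''$.

Lemma 2 now gives $\pi(x'')\ge\tilde s^i(x_i')-C\varepsilon^{-2}$. Together with (11), (12) and $\Pr(X\in\mathcal T_i)\le\varepsilon^3$, this bounds the expected loss on $\mathcal T_i$ by $C\varepsilon$.

**All other types.** These have two coordinates $i\ne j$ above $H_1$. Let $\nu_i=\Pr(X_i>H_1)\le\varepsilon$. Conditioning on $\{X_i>H_1,\ X_j>H_1\}$ preserves independence. So, if this event has positive probability, the original mechanism earns at most
$$\nu_i\nu_j\cdot C\big(1/\nu_i+1/\nu_j+k\big)\le C\varepsilon$$
on it. Since $\pi\ge0$, the expected loss on this class is at most $C\varepsilon$.

This proves (10), and with it part 3. ∎
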